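# Supersingular representations of large dimension and a counterexample to the infinitesimal character conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F\neq\mathbb Q_p$ be a finite extension of $\mathbb Q_p$. We construct absolutely irreducible admissible mod $p$ representations of $\mathrm{GL}_2(F)$ whose Gelfand–Kirillov dimension exceeds $[F:\mathbb Q_p]$. For $p>2$ we obtain absolutely irreducible admissible unitary Banach representations of $\mathrm{GL}_2(F)$ with no infinitesimal character. This disproves a conjecture of Dospinescu and Schraen.

## 1. Introduction

Let $F/\mathbb Q_p$ have degree $d$, ring of integers $\mathcal O$ and residue field $\mathbb F_q$. The *Gelfand–Kirillov dimension* of a nonzero admissible smooth mod $p$ representation $\pi$ is the integer $\delta(\pi)$ such that the invariants of level $p^n$ have dimension $\asymp p^{n\delta(\pi)}$. The dimension of an admissible unitary Banach representation is that of the reduction of its unit ball.

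Dospinescu and Schraen [DS] conjectured that the locally analytic vectors $\Pi^{\rm la}$ of an absolutely irreducible admissible Banach representation $\Pi$ of a $p$-adic reductive group have an infinitesimal character; see also [DPS2, §1.2]. A related question is whether the dimension of an irreducible admissible mod $p$ representation is at most that of the flag variety, as it is for complex representations. For $\mathrm{GL}_2(F)$ this bound would be $d$.

**Previous results.**

* The conjecture holds when $\Pi^{\rm la}$ is itself absolutely irreducible [DS], and for unitary representations of $\mathrm{GL}_2(\mathbb Q_p)$ [Do]. Many Hecke eigenspaces in completed cohomology have an infinitesimal character [DPS2].
* For unramified $F$, many mod $p$ representations of global origin have dimension $d$ [BHHMS, HW].
* Improving the bound $<2d$ of [DPS1], Sorgdrager proved the following.

> **Theorem S** ([So, main theorem]). *Let $p>2$. If $\Pi$ is an admissible Banach representation of $\mathrm{GL}_2(F)$ over a finite extension of $\mathbb Q_p$ and $\Pi^{\rm la}$ has an infinitesimal character, then $\delta(\Pi)\le d$.*

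* For $p>2$ and admissible representations with a central character satisfying a Casimir annihilation condition, Zhao [Zh] proved $\delta\in\{0,d\}$, and Dotto, Le, Le Hung and Morra [DLLM] deduced finite length.

To my knowledge, no irreducible admissible representation of $\mathrm{GL}_2(F)$ of dimension greater than $d$ was known. We answer both questions negatively.

**Theorem A.** *Let $F\ne\mathbb Q_p$, with $p$ arbitrary. There is an absolutely irreducible admissible supersingular representation $\pi$ of $\mathrm{GL}_2(F)$ over a finite field of characteristic $p$, with trivial central character, such that $\delta(\pi)\ge d+1$.*

**Theorem B.** *Let $F\neq\mathbb Q_p$. There is an absolutely irreducible admissible unitary Banach representation $\Sigma$ of $\mathrm{GL}_2(F)$ over a finite extension of $\mathbb Q_p$, with trivial central character, such that $\delta(\Sigma)\ge d+1$. If $p>2$, then $\Sigma^{\rm la}$ has no infinitesimal character.*

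**Corollary C.** *For $F\ne\mathbb Q_p$ and every $n\ge2$, the group $\mathrm{GL}_n(F)$ has an irreducible admissible $\overline{\mathbb F}_p$-representation of dimension greater than $d\binom n2$.*

Theorem S is used only for the last sentence of Theorem B. The examples come from a Baire category argument, and we do not determine their exact dimension.

**Method.** Schraen [Sc] (for $d=2$) and Wu [Wu] (for all $d\ge2$) proved that supersingular representations are not finitely presented. Building on [Em] and [Hu], they study the module generated by a weight under the unipotent Iwasawa algebra and a contracting diagonal element, and show by homological algebra that new relations must keep appearing.

In §5 we make this idea quantitative: if $\delta(\pi)\le d$, the modules of new relations have unbounded Loewy length. In §4 we show that new relations can be perturbed by regluing the representation along the Iwahori subgroup. For a generic gluing, large relation modules force $\pi$ to contain all their matrix coefficients. In §6 we show that these span a representation of dimension at least $d+1$.

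## 2. Notation

Assume $d\ge2$. Let $\varpi$ be a uniformizer, $e$ the ramification index, $k=\mathbb F_q$ and $Q=p^d$. Until §7, representations are smooth and over $k$.

Put $G=\mathrm{PGL}_2(F)$ and $G_0=\mathrm{PGL}_2(\mathcal O)$. Let $I\subset G_0$ be the upper Iwahori subgroup and $I_1$ its pro-$p$ Sylow subgroup. Set
$$\tau=\begin{pmatrix}0&1\\ \varpi&0\end{pmatrix},\qquad \varphi=\begin{pmatrix}p&0\\0&1\end{pmatrix},\qquad U_j=\begin{pmatrix}1&p^j\mathcal O\\0&1\end{pmatrix}\quad(j\in\mathbb Z).$$
Put $G_1=I\rtimes\langle\tau\rangle$. The action on the Bruhat–Tits tree gives $G=G_0*_IG_1$. In general, $G_n$ means $G_0$ or $G_1$ according to the parity of $n$. Let $o$ be the vertex fixed by $G_0$. The group $K_n=\ker(G_0\to\mathrm{PGL}_2(\mathcal O/p^n))$ is the pointwise stabilizer of the ball of radius $en$ about $o$.

The group $K_2$ is uniform of dimension $3d$. Let $\Lambda=k[[K_2]]$, with maximal ideal $\mathfrak n$. Then $\operatorname{gr}\Lambda$ is a polynomial ring, and
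$$\mathfrak n^{3dp^n}\subset (K_{n+2}-1)\Lambda\subset\mathfrak n^{p^n}.\tag{2.1}$$
For a nonzero finitely generated $\Lambda$-module $M$, let $\delta(M)$ be the degree of the eventual polynomial $j\mapsto\dim M/\mathfrak n^jM$. It does not increase on passing to subquotients. For admissible $\pi$, (2.1) gives $\delta(\pi)=\delta(\pi^\vee)$.

On $U_0$-invariants we have the operator $X=\sum_{u\in U_0/U_1}u\varphi$. The letters $c,C$ denote positive constants, which may change from line to line.

## 3. A family of admissible representations

We use Paškūnas's method of gluing injective envelopes [Pa]. Let $\Omega=\bigoplus_\sigma\operatorname{inj}_{G_0}\sigma$, where $\sigma$ runs once through the irreducible representations of $G_0$. Denote this action by $\rho_0$.

Decompose $M=\Omega^{I_1}=\bigoplus_\chi M_\chi$ under $I/I_1\cong\mathbb F_q^\times$. Then $M_\chi=\operatorname{Hom}_{G_0}(\operatorname{Ind}_I^{G_0}\chi,\Omega)$. The operator
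$$T=\sum_{\beta\in\mathbb F_q}\begin{pmatrix}[\beta]&1\\1&0\end{pmatrix}:M_\chi\to M_{\chi^{-1}}$$
is induced by the standard intertwiner. The functor $\operatorname{Hom}_{G_0}(-,\Omega)$ is exact and takes each irreducible representation to a line. The structure of principal series of $\mathrm{GL}_2(\mathbb F_q)$ (see [Pa, §3] and [BP, §2]) therefore gives the following.

* If $\chi\ne\chi^{-1}$, the two principal series have the same length, and the intertwiners have irreducible images and compose to zero. So $\dim M_\chi=\dim M_{\chi^{-1}}$, and in each space $\operatorname{im}T$ is a line contained in the hyperplane $\ker T$.
* If $\chi=\chi^{-1}$, the principal series is the sum of a character and a twist of the Steinberg representation. So $M_\chi$ is the direct sum of the two lines $\ker T$ and $\operatorname{im}T$.

Define an involution $\tau$ of $M$ as follows. In the first case it exchanges $M_\chi$ and $M_{\chi^{-1}}$, matching the two flags. In the second it exchanges the two lines. Then $T\tau T=0$, and $M=\operatorname{Ind}_I^{G_1}M'$ for an $I$-stable subspace $M'$ containing at least one of $\chi,\chi^{-1}$ for every $\chi$.

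As representations of $I$, both $\Omega$ and $\operatorname{Ind}_I^{G_1}\operatorname{inj}_IM'$ are injective envelopes of $M$. Identify them by an isomorphism that is the identity on $M$. This gives an action $\rho_1$ of $G_1$ on $\Omega$. For $i=0,1$, the representation $\rho_i$ is injective and contains every irreducible representation of $G_i$.

Let $\mathcal U$ be the profinite group of $I$-automorphisms of $\Omega$ that are the identity on $M$, with the topology of pointwise convergence. Any $I$-endomorphism that is the identity on $M$ lies in $\mathcal U$: it is injective, hence bijective on each finite set $\Omega^{K_n}$.

For $x=(a_0,a_1)\in\mathcal U^2$, let $G_i$ act by $a_i\rho_ia_i^{-1}$. This defines an admissible representation $\Omega_x$ of $G$. The operators $T$ and $\tau$ on $M$ do not depend on $x$.

**Lemma 3.1.** *The representation $\Omega_x$ has no nonzero $\mathrm{SL}_2(F)$-fixed vector, and $X$ is locally nilpotent on $\Omega_x^{U_0}$.*

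*Proof.* If the $G$-stable space of $\mathrm{SL}_2(F)$-fixed vectors is nonzero, it contains some $0\neq v\in M_\chi$. Then $\chi^2=1$ and $Tv=T\tau v=0$, contrary to the choice of $\tau$.

Put $S=\sum_\beta\left(\begin{smallmatrix}\varpi&[\beta]\\0&1\end{smallmatrix}\right)$. On $U_0$-invariants, $S$ commutes with the diagonal units and $X=\operatorname{diag}(p\varpi^{-e},1)S^e$. On $M$ we have $S=T\tau$, so $S^2M=0$.

For $n\ge m\ge1$, let $P_{m,n}$ be the product of $U_0$, $\operatorname{diag}(1+\varpi^m\mathcal O,1)$ and $\left(\begin{smallmatrix}1&0\\ \varpi^n\mathcal O&1\end{smallmatrix}\right)$. It is a group, and $P_{1,1}=I_1$. The operator $S$ maps $P_{m,n+1}$-invariants to $P_{m,n}$-invariants, since it is $\operatorname{diag}(\varpi,1)$ followed by a trace. Thus $\Omega_x^{U_0}$ is the union of the finite-dimensional $S$-stable spaces $\Omega_x^{P_{m,m}}$.

Let $Z$ be the largest subspace of $\Omega_x^{P_{m,m}}$ on which $S$ is bijective. The pro-$p$ group $\operatorname{diag}(1+\varpi\mathcal O,1)$ acts on $Z$. Its invariants are fixed by $P_{1,m}$, so they are killed by $S^{m+1}$. Hence they vanish, and $Z=0$. ∎

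## 4. Relation modules and generic gluings

Let $\pi=k[G]v$ be a smooth representation. Put $E_{-1}=0$, $E_0=k[G_0]v$ and $E_n=k[G_n]E_{n-1}$ for $n\geq 1$. These spaces are finite-dimensional and exhaust $\pi$. For $n\ge1$, the *$n$-th relation module* is the $G_n$-representation
$$Y_n=\ker\big(\operatorname{Ind}_I^{G_n}(E_{n-1}/E_{n-2})\longrightarrow\pi/E_{n-2}\big).$$

For $v,v'\in\Omega$, the set
$$O_{v,v'}=\{x\in\mathcal U^2: v'\in k[G]v\text{ in }\Omega_x\}$$
is open, because each $gv$ is a locally constant function of $x$. Call $x$ *generic* if it lies on the boundary of none of these sets. Since $\Omega$ is countable, generic points are dense by Baire's theorem.

**Proposition 4.1.** *Let $x$ be generic, $\pi=k[G]v\subset\Omega_x$, and $i\in\{0,1\}$. Suppose that a representation $V$ of $G_i$ is a subquotient of $Y_n$ for infinitely many $n\equiv i\pmod 2$. Then every $G_i$-map $\psi:V\to\Omega_x$ has image in $\pi$.*

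*Proof.* Let $v'\in\psi(V)$. Let $W\subset\Omega$ be any finite-dimensional $I$-stable subspace containing $M$ and $v'$. Choose $n\geq 2$ as in the hypothesis, so large that $W\cap\pi\subset E_{n-2}$.

View $\psi$ as a map from a subrepresentation of $Y_n$. By $G_i$-injectivity it extends to $\operatorname{Ind}_I^{G_i}(E_{n-1}/E_{n-2})$. The extension has the form $g\otimes z\mapsto g\epsilon(z)$ for an $I$-map $\epsilon:E_{n-1}/E_{n-2}\to\Omega$. Thus there are $g_l\in G_i$ and $z_l\in E_{n-1}$ with
$$z:=\sum_l g_lz_l\in E_{n-2},\qquad\sum_l g_l\epsilon(z_l)=v'.$$

The space $E_{n-1}/E_{n-2}$ embeds in $\Omega/(E_{n-2}+W)$. By $I$-injectivity, $\epsilon$ therefore extends to an $I$-endomorphism of $\Omega$ killing $E_{n-2}+W$. Put $a=1+\epsilon\in\mathcal U$. Let $x'$ be the point for which $g\in G_i$ acts by $g*y=a^{-1}gay$, while the action of $G_{1-i}$ is unchanged.

The action of $G_i$ on $E_{n-2}$ is unchanged. Hence $E_{n-1}$ still lies in the subrepresentation of $\Omega_{x'}$ generated by $v$. So does
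$$\sum_l g_l*z_l=a^{-1}(z+v')=z+v'.$$
Therefore $x'\in O_{v,v'}$. As $W$ exhausts $\Omega$, the points $x'$ tend to $x$. By genericity, $x\in O_{v,v'}$. ∎

## 5. A quantitative Schraen–Wu theorem

**Theorem 5.1.** *Let $\pi=k[G]v$ be admissible, with $0\ne v\in\pi^{I_1}$. Assume that $\pi^{\mathrm{SL}_2(F)}=0$ and that $X$ is locally nilpotent on $\pi^{U_0}$. If some $K_a$ with $a\geq 1$ acts trivially on all the $Y_n$, then $\delta(\pi)>d$.*

Write $A=k[[U_0]]=k[[t_1,\dots,t_d]]$, where the $1+t_l$ form a $\mathbb Z_p$-basis of $U_0$. Let $\mathfrak m$ be its maximal ideal. Conjugation by $\varphi$ induces $\phi(t_l)=t_l^p$. The functor $\Phi=A\otimes_{\phi,A}-$ is exact and multiplies dimensions by $Q$. For $s,b\ge0$,
$$(\Phi^sV)^{U_{s+b}}=\Phi^s(V^{U_b}),\qquad(\Phi^sV)^{U_0}=\Big(\sum_{u\in U_0/U_s}u\Big)\otimes V^{U_0}.\tag{5.1}$$

Put $V_n=A\varphi^nv$, which is fixed by $U_n$. The maps $f\otimes y\mapsto f\varphi^sy$ give exact sequences
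$$0\to N_{n,s}\to\Phi^sV_n\to V_{n+s}\to0.\tag{5.2}$$

We suppose that $\delta(\pi)\le d$ and derive a contradiction in five steps.

### Step 1. The module $N_{m,1}$ has $\mathfrak m$-Loewy length at most $C(m+1)p^{m/2}$.

Let $\Xi=\operatorname{c-Ind}_{G_0}^GE_0$. It is a direct sum indexed by the vertices of the tree, and it maps onto $\pi$. Let $c_n$ be the point fixed by $G_n$, which is either $o$ or the midpoint of $[o,\tau o]$. Let $B_n$ be the set of vertices within distance $n/2$ of $c_n$, and let $\Xi_n$ be the part of $\Xi$ supported on $B_n$. The image of $\Xi_n$ is $E_n$. Put $R_n=\ker(\Xi_n\to\pi)$, so that $R_0=0$.

The cosets $G_n/I$ index the directions at $c_n$. Hence $\Xi_n/\Xi_{n-2}=\operatorname{Ind}_I^{G_n}(\Xi_{n-1}/\Xi_{n-2})$, and so
$$Y_n=\frac{R_n+\Xi_{n-2}}{k[G_n]R_{n-1}+\Xi_{n-2}}\cong R_n/k[G_n]R_{n-1}.\tag{5.3}$$

For $u\in U_0/U_1$, let $\mathcal T_u$ be the set of vertices whose geodesic to $o$ passes through $u\varphi o$. Define a $U_0$-map
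$$\partial:\Xi\to\bigoplus_{u\in U_0/U_1}\pi=\operatorname{Ind}_{U_1}^{U_0}\pi$$
whose $u$-component restricts to $\mathcal T_u$ and then maps to $\pi$.

Put $\ell=e(m+1)$, and identify $\Phi V_m$ with $\bigoplus_uu\varphi V_m$. Each element of $u\varphi V_m$ lifts to an element of $\Xi$ supported on $\mathcal T_u\cap B_{2\ell}$. It follows that $N_{m,1}\subset\partial R_{2\ell}$.

Filter $R_{2\ell}$ by the $U_0$-stable subspaces
$$\mathcal R_n=\sum_{n'\le n}\ \sum_{g\,:\,gB_{n'}\subset B_{2\ell}}gR_{n'}\qquad(0\le n\le2\ell).$$
Suppose $gB_n\subset B_{2\ell}$. Then $\operatorname{dist}(gc_n,o)\le\ell-n/2$.

If $gB_n$ contains no vertex $u\varphi o$, it either lies in a single $\mathcal T_u$ or misses them all. In both cases $\partial(gR_n)=0$.

Otherwise $\operatorname{dist}(gc_n,o)\le n/2+e$. Adding the two bounds gives $\operatorname{dist}(go,o)\le e(m+3)/2$. Thus $U_j\subset gK_ag^{-1}$ for $j=a+\lceil(m+3)/2\rceil$. By (5.3), $(U_j-1)gR_n\subset\mathcal R_{n-1}$.

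So $U_j$ acts trivially on each of the $2\ell$ quotients $\partial\mathcal R_n/\partial\mathcal R_{n-1}$. Each is therefore killed by $\mathfrak m^{dp^j}$, which proves the claim.

### Step 2. There are integers $b(n)\ge0$, with $n-b(n)\to\infty$, such that $U_{s+b(n)}$ fixes $N_{n,s}$ for all $s$.

The module $N_{n,s}$ has a filtration with quotients $\Phi^{s-r-1}N_{n+r,1}$ for $0\le r<s$. If $\mathfrak m^L$ kills $N$, then $\mathfrak m^{p^i(L+d)}$ kills $\Phi^iN$. Hence the Loewy length of $N_{n,s}$ is at most
$$C\sum_{r\ge0}p^{s-r}(n+r+1)p^{(n+r)/2}\le C'(n+1)p^{s+n/2}.$$
Since $U_j-1\subset\mathfrak m^{p^j}$, we can take $b(n)=n/2+O(\log(n+2))$.

### Step 3. Growth of $V_n$.

A smooth vector fixed by every $U_j$ is fixed by $\mathrm{SL}_2(F)$. So for large $n$, the vector $v$ is not fixed by $U_{b(n)-n}$, and therefore $V_n^{U_{b(n)}}\ne V_n$. By Step 2 and (5.1), $N_{n,s}\subset\Phi^s(V_n^{U_{b(n)}})$. This gives $\dim V_{n+s}\ge Q^s$ for all $s$.

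The non-increasing sequence $Q^{-n}\dim V_n$ thus has a limit $\kappa>0$. Put $\eta_n=\dim V_n-\kappa Q^n=o(Q^n)$. By (5.2), $\dim N_{n,s}\le Q^s\eta_n$ for all $n$ and $s$.

Let $Z=V_n^{U_i}$ with $i\ge0$. It is fixed by some $K_m$. For $s\ge m$, the Iwahori factorization gives $\varphi^{-s}K_{i+s}\varphi^s\subset U_iK_m$. Hence $A\varphi^sZ\subset\pi^{K_{i+s}}$, and $\delta(\pi)\le d$ gives
$$Q^s(\dim Z-\eta_n)\le\dim\pi^{K_{i+s}}\le CQ^{i+s}.$$
So $\dim V_n^{U_i}\le CQ^i+\eta_n$.

Choose positive integers $\lambda_n=o(p^n)$ with $\lambda_n^d\ge\eta_n$. Since $V_n[\mathfrak m^{p^i}]\subset V_n^{U_i}$, we obtain
$$\dim V_n[\mathfrak m^\lambda]\le C\lambda^d\qquad\text{for all }n\text{ and all }\lambda\ge\lambda_n.\tag{5.4}$$

### Step 4. There is $r_0\geq 0$ such that, for each $r\ge r_0$, the trace $V_n^{U_{n-r_0}}\to V_n^{U_{n-r}}$ is nonzero for infinitely many $n$.

Let $D_n$ be the linear dual of the $A$-module $V_n$, and choose minimal generators $y_1,y_2,\dots$ of it. Filter $\operatorname{gr}_{\mathfrak m}D_n$ by the submodules generated by $y_1,\dots,y_l$. The quotients are $k[t]/\mathfrak b_l$ for homogeneous ideals $\mathfrak b_l\supset(t_1^{p^n},\dots,t_d^{p^n})$ of $k[t]=k[t_1,\dots,t_d]$.

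Let $\omega_l\le p^n$ be the least degree of a nonzero element of $\mathfrak b_l$. Let $h_l(\lambda)$ be the dimension of the part of $k[t]/\mathfrak b_l$ in degrees $<\lambda$. Then
$$\sum_lh_l(\lambda)=\dim V_n[\mathfrak m^\lambda],\qquad h_l(\lambda)\ge\lambda^d/d!\quad\text{if }\lambda\le\omega_l.$$

By (5.4), the set $\mathcal S_n=\{l:\omega_l>\lambda_n\}$ has bounded size. Pass to a subsequence on which its size is constant and the ratios $\omega_l/p^n$, for $l\in\mathcal S_n$ taken in order, converge. Increase $\lambda_n$, keeping it $o(p^n)$, to remove the indices with limit zero. Now $|\mathcal S_n|=\rho$ is constant and $\omega_l\ge cp^n$ for $l\in\mathcal S_n$.

Let $l\notin\mathcal S_n$, and let $t^\alpha$ be a monomial outside the initial ideal of $\mathfrak b_l$ for some monomial order. Write $\alpha=\lambda_n\alpha'+\alpha''$, with the coordinates of $\alpha''$ in $[0,\lambda_n)$. Then $t^{\alpha''}$ is also outside the initial ideal. Some coordinate of $\alpha'$ is zero, because $\omega_l\le\lambda_n$. Using (5.4), we get
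$$\sum_{l\notin\mathcal S_n}\dim k[t]/\mathfrak b_l\le d\,\lceil p^n/\lambda_n\rceil^{d-1}\sum_lh_l(d\lambda_n)\le Cp^{n(d-1)}\lambda_n=o(Q^n).\tag{5.5}$$
Since $\dim D_n\ge\kappa Q^n$, it follows that $\rho\ge1$.

Choose $r_0$ with $dp^{-r_0}\le c$. Put $j=n-r_0$ and $\lambda=dp^j$. The $y_l$ with $l\in\mathcal S_n$ define a map $(A/\mathfrak m^\lambda)^\rho\to D_n/\mathfrak m^\lambda D_n$. It is injective: in a homogeneous relation of degree $<\lambda$, the last nonzero coefficient would lie in some $\mathfrak b_l$ with $\omega_l\ge\lambda$. By (5.5), its cokernel has dimension $o(Q^n)$. Dually, we have
$$0\to Z_n\to V_n[\mathfrak m^\lambda]\to\big((A/\mathfrak m^\lambda)^*\big)^\rho\to0,\qquad\dim Z_n=o(Q^n).$$

Take $U_j$-invariants, noting that $\mathfrak m^\lambda\subset(U_j-1)A$. We get a $U_0$-map
$$V_n^{U_j}\to k[U_0/U_j]^\rho$$
whose cokernel has dimension at most $\dim H^1(U_j,Z_n)\le d\dim Z_n=o(Q^n)$. On the target, the trace to $U_{n-r}$-invariants has rank $\rho Q^{n-r}$. For fixed $r$ and large $n$ in the subsequence, this trace therefore cannot vanish on the image.

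### Step 5. The contradiction.

Fix $m$ with $m-b(m)\ge r_0+1$. By local nilpotence, choose $r\ge m$ with $X^{r-m}V_m^{U_0}=0$. Choose $n\geq r$ as in Step 4, and put $j=n-r_0$ and $s=n-m$. Let $z\in V_n^{U_j}$ have nonzero trace to $U_{n-r}$-invariants.

By Step 2, $U_{j-1}$ acts trivially on $N=N_{m,s}$. The corestriction $H^1(U_j,N)\to H^1(U_{j-1},N)$ is therefore composition with the transfer $u\mapsto u^{p^d}$. **Because $d\ge2$**, the transfer takes $U_{j-1}$ into $U_j^p$, so the corestriction is zero.

The connecting maps of (5.2) commute with corestriction. Hence the trace of $z$ in $V_n^{U_{j-1}}$ lifts to $(\Phi^sV_m)^{U_{j-1}}$. Taking a further trace shows that $(\Phi^sV_m)^{U_{n-r}}$ has nonzero image in $\pi$. But by (5.1) this image is
$$A\varphi^{n-r}X^{r-m}V_m^{U_0}=0.$$
This contradiction proves Theorem 5.1. ∎

## 6. Two-sided ideals

**Theorem 6.1.** *If $J\subset\Lambda$ is a two-sided ideal of infinite codimension, then $\delta(\Lambda/J)\ge d+1$.*

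In this section $A=k[[U_2]]=k[[t_1,\dots,t_d]]\subset\Lambda$, where the $1+t_l$ form a $\mathbb Z_p$-basis of $U_2$. Let $\operatorname{ord}$ be its $\mathfrak m$-adic order. The group $\Gamma=1+p^2\mathcal O$, embedded in $K_2$ by $\gamma\mapsto\operatorname{diag}(\gamma,1)$, acts on $A$ by conjugation.

Hu, Morra and Schraen [HMS] showed that nonzero $\mathcal O^\times$-stable ideals of $A$ are open. We need a quantitative counterpart.

Let $\mathbf C\supset k$ be an algebraically closed field, complete for a nontrivial real valuation $\operatorname{val}$. Put $\mathcal H=\operatorname{Hom}_{\rm cont}(U_2,1+\mathfrak m_{\mathbf C})$. This is an $F$-vector space, and its elements are the continuous $k$-algebra maps $A\to\mathcal O_{\mathbf C}$. For $\xi\in\mathcal H$ and $g\in A$, put
$$w_\xi(g)=\inf_{\gamma\in\Gamma}\operatorname{val}\big((\gamma\xi)(g)\big).$$

Let $\mathcal G$ be $\mathfrak m_{\mathbf C}$ with a Lubin–Tate $\mathcal O$-module structure, so that $\varpi$ acts by $z\mapsto z^q$. We use the following fact.

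> **(FF)** *There is a surjective $F$-multilinear map $\mathcal G^d\to\mathcal H$, induced by a morphism of perfectoid open polydiscs.*

Indeed, $\mathcal G=H^0(\mathcal X_F,\mathcal O(1))$ for the Fargues–Fontaine curve $\mathcal X_F$, functorially in the perfectoid base [FS, Prop. II.2.2]. The same statement for $\mathbb Q_p$ identifies $\mathcal H$ with
$$H^0(\mathcal X_{\mathbb Q_p},\mathcal O(1))\otimes_{\mathbb Q_p}F\cong H^0(\mathcal X_F,\mathcal O(d)).$$
The map in (FF) is multiplication of sections. It is surjective because, over $\mathbf C$, every section of $\mathcal O(d)$ is a product of $d$ sections of $\mathcal O(1)$ [FF, Thm. 6.2.1].

**Lemma 6.2.** *Let $\xi\in\mathcal H$ be nontrivial. There is $c>0$ such that, for all large $N$ and all $g\in A$,*
$$w_\xi(g)\ge N\ \Longrightarrow\ \operatorname{ord}g\ge cN/(\log N)^d.$$

*Proof.* After enlarging $\mathbf C$, there is $\eta\in\mathcal H$ with $\operatorname{val}\eta(g)=\operatorname{ord}g$ for all $g$. Namely, send the $t_l$ to a fixed element of valuation $1$ times units with algebraically independent residues.

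Factor $\xi$ and $\eta$ by (FF), and change one factor at a time. It then suffices to prove the following claim. Let $h:\mathcal G\to\mathcal H$ be multiplication by $d-1$ fixed factors, and let $y,y'\in\mathcal G$ be nonzero. Then, for large $N$,
$$w_{h(y)}(g)\ge N\ \Longrightarrow\ w_{h(y')}(g)\ge cN/\log N.\tag{6.1}$$
All constants below are independent of $g$ and $N$.

For $i\in\mathbb Z$ put $\mathbb D_i=\{z:\operatorname{val}z\ge q^i\operatorname{val}y\}=\varpi^i\mathbb D_0$. Its cosets in $\mathcal G$ are ordinary closed discs of the same radius. Fix $i_0\le0$ with $y'\in\mathbb D_{i_0}$.

Put $f(z)=h(z)(g)$. On $\mathbb D_{i_0-1}$, this function satisfies $\operatorname{val}f\ge0$ and is a uniform limit of polynomials in $z^{1/p^\infty}$.

The functions $h(z)(t_l)$ are topologically nilpotent on $\mathbb D_0$, so they have valuation at least some $c>0$ there. On $\mathbb D_{en}=p^n\mathbb D_0$ they therefore have valuation at least $cp^n$. Choose $n\ge2$ with $cp^n\ge N$ and $n=O(\log N)$. The hypothesis of (6.1) then gives
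$$\operatorname{val}f\ge N\quad\text{on }\gamma y+\mathbb D_{en},\text{ for all }\gamma\in\Gamma.\tag{6.2}$$

Changing $f$ by an error of valuation at least $N$, we may assume $f=P^{1/p^m}$ for a nonzero polynomial $P$. For a closed disc $\Delta$, let $\mu(\Delta)=\inf_\Delta\operatorname{val}f$, and let $\nu(\Delta)$ be $p^{-m}$ times the number of zeros of $P$ in $\Delta$, with multiplicity. Suppose $\Delta'\subset\Delta$ have valuative radii $r'>r$. Factoring $P$ into linear factors gives
$$\nu(\Delta')(r'-r)\le\mu(\Delta')-\mu(\Delta)\le\nu(\Delta)(r'-r).\tag{6.3}$$

Put $\omega=\mu(\mathbb D_{i_0})$. Since $\mu(\mathbb D_{i_0-1})\ge0$, (6.3) gives $\nu(\mathbb D_{i_0})\le C\omega$. For $\Delta_{2e}=y+\mathbb D_{2e}$ it follows that both $\nu(\Delta_{2e})$ and $\mu(\Delta_{2e})$ are at most $C\omega$.

For $i\ge2e$, a disc $\Delta_i=\gamma y+\mathbb D_i$ with $\gamma\in\Gamma$ contains $q$ disjoint discs $\gamma'y+\mathbb D_{i+1}$ with $\gamma'\in\Gamma$. Choose $\Delta_{i+1}$ among them with $\nu(\Delta_{i+1})\le\nu(\Delta_i)/q$. Then $\nu(\Delta_i)\le Cq^{-i}\omega$, and (6.3) gives $\mu(\Delta_{i+1})-\mu(\Delta_i)\le C\omega$, uniformly in $i$.

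By (6.2), $N\le\mu(\Delta_{en})\le Cn\omega$. Since $\Gamma y'\subset\mathbb D_{i_0}$, this proves (6.1). ∎

*Proof of Theorem 6.1.* Put $J_j=J+\mathfrak n^j$ and $\mathfrak a_j=A\cap J_j$. The formula $\|g\|=2^{-\sup\{j\,:\,g\in\mathfrak a_j\}}$ defines a submultiplicative seminorm on $A$.

*Some $t_l$ has nonzero spectral radius.* Suppose not. Then for every integer $B\geq 1$ and all large $n$, the group $U_{n+2}$ maps trivially to $(\Lambda/J_{Bp^n})^\times$. So does its normal closure in $K_2$.

Three distinct $K_2$-conjugates of $\operatorname{Lie}U_2$ span $\operatorname{Lie}G$. By the inverse function theorem, this normal closure contains $K_{n+n_0}$, for a fixed $n_0$ and all large $n$. By (2.1), $\mathfrak n^{Cp^n}\subset J+\mathfrak n^{Bp^n}$ with $C$ independent of $B$. Taking $B>C$ and applying Nakayama's lemma shows that $J$ has finite codimension, a contradiction.

*The ideals $\mathfrak a_j$ have large order.* The spectral radius is the maximum over bounded multiplicative seminorms [Be, Thm. 1.3.1]. So there are a field $\mathbf C$ and a nontrivial $\xi\in\mathcal H$ with $\operatorname{val}\xi(g)\ge j$ for all $j$ and all $g\in\mathfrak a_j$. Each $\mathfrak a_j$ is $\Gamma$-stable. Lemma 6.2 then gives, for large $j$,
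$$\mathfrak a_j\subset\mathfrak m^{2L},\qquad L=\lfloor cj/(\log j)^d\rfloor.\tag{6.4}$$

*The torus contributes one more dimension.* We use Artin's argument for the independence of automorphisms. Let $s$ be maximal with $sp^{s+2}\le L$. Put $u=1+t_1$, and $\gamma_i=1+p^2i\in\Gamma$ for $0\le i<p^s$.

Suppose $\sum_ig_i\gamma_i\in J_j$ with $g_i\in A$. The operator $z\mapsto zu-u^{\gamma_l}z$ preserves $J_j$, and sends $g\gamma_i$ to $(u^{\gamma_i}-u^{\gamma_l})g\gamma_i$ for $g\in A$. Applying these operators for all $l\ne i$ gives
$$g_i\prod_{l\ne i}(u^{\gamma_i}-u^{\gamma_l})\in\mathfrak a_j.$$
The product over $l$ has order $\sum_{l\ne i}p^{2+v_p(i-l)}\le sp^{s+2}\le L$. By (6.4), every $g_i$ lies in $\mathfrak m^L$. Consequently
$$\dim\Lambda/J_j\ge p^s\dim A/\mathfrak m^L\ge c\,j^{d+1}/(\log j)^{d^2+d+1}.$$
The left side is eventually a polynomial in $j$ of degree $\delta(\Lambda/J)$. That degree is therefore at least $d+1$. ∎

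## 7. Proofs of the main results

**Theorem 7.1.** *If $x$ is generic, every nonzero subrepresentation of $\Omega_x$ has dimension $\delta\ge d+1$.*

*Proof.* It suffices to treat $\pi=k[G]v$ with $0\ne v\in\Omega^{I_1}$.

Suppose first that the Loewy lengths of the $k[[G_n]]$-modules $Y_n$ are bounded. Then some $K_a$ acts trivially on all of them, and Lemma 3.1 and Theorem 5.1 give the result.

Otherwise the Loewy lengths are unbounded along one parity $i$. Let $\mathfrak r$ be the radical of $k[[G_i]]$. For each $j$, infinitely many $Y_n$ with $n\equiv i$ have a cyclic subquotient of Loewy length $j$. The ring $k[[G_i]]/\mathfrak r^j$ is finite, so a single such module $W_j$ occurs for infinitely many $n$.

Let $\mathcal C\subset C^\infty(G_i,k)$ be the span of the matrix coefficients of all the $W_j$. It is infinite-dimensional and stable under left and right translation. So $\mathcal C^\vee=k[[G_i]]/J'$ for a two-sided ideal $J'$ of infinite codimension. Since $K_2$ has finite index in $G_i$, the ideal $J'\cap\Lambda$ has infinite codimension in $\Lambda$. As $\Lambda/(J'\cap\Lambda)$ embeds in $\mathcal C^\vee$, Theorem 6.1 gives $\delta(\mathcal C)\ge d+1$.

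The representation $\Omega_x|_{G_i}$ is injective and contains every irreducible representation. Hence there is a $G_i$-embedding $C^\infty(G_i,k)\hookrightarrow\Omega_x^{\oplus r}$ for some finite $r$. The space $\mathcal C$ is a sum of homomorphic images of the $W_j$, so by Proposition 4.1 it lands in $\pi^{\oplus r}$. Thus $\delta(\pi)\ge d+1$. ∎

Fix a generic $x$. For a finite extension $k'/k$, the $k$-representation $\Omega_x\otimes k'$ is a finite sum of copies of $\Omega_x$. So its nonzero subrepresentations also have $\delta\ge d+1$. Moreover, the subrepresentations of $\Omega_x\otimes\bar k$ satisfy the descending chain condition, because its dual is a noetherian module.

**Proof of Theorem A.** Choose a minimal nonzero subrepresentation of $\Omega_x\otimes\bar k$. It is generated by one vector, so it descends to an absolutely irreducible admissible $\pi\subset\Omega_x\otimes k'$ with $k'$ finite. We have $\delta(\pi)\ge d+1$.

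The irreducible representations that are not supersingular are subquotients of principal series [BL], and these have dimension at most $d$. So $\pi$ is supersingular. Inflate it to $\mathrm{GL}_2(F)$. ∎

**Proof of Theorem B.** Let $W(k)$ be the ring of Witt vectors. For $i=0,1$, the module $\Omega_x^\vee$ is finitely generated and projective over $k[[G_i]]$. It therefore lifts to a finitely generated projective $W(k)[[G_i]]$-module $P_i$.

Both $P_0$ and $P_1$ are projective over $W(k)[[I]]$, so the identity of $\Omega_x^\vee$ lifts to an isomorphism $P_0|_I\cong P_1|_I$. Gluing along it gives an action of $G=G_0*_IG_1$ on $P_0$. By Schneider–Teitelbaum duality [ST],
$$\Pi=\operatorname{Hom}^{\rm cont}_{W(k)}(P_0,W(k))[1/p]$$
is an admissible unitary Banach representation of $G$ with reduction $\Omega_x$.

Consider pairs $(L,\Sigma)$, where $L$ is a finite extension of $W(k)[1/p]$ in a fixed algebraic closure and $\Sigma\subset\Pi\otimes L$ is a nonzero closed subrepresentation. For the induced norm, the reduction $\overline\Sigma$ is a nonzero subrepresentation of $\Omega_x\otimes k_L$. Choose a pair for which $\overline\Sigma\otimes\bar k$ is minimal.

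Let $L'/L$ be finite, and let $\Sigma'\subset\Sigma\otimes_LL'$ be a nonzero closed subrepresentation. By minimality, $\Sigma'$ and $\Sigma\otimes_LL'$ have the same reduction. By completeness they are equal. So $\Sigma$ is absolutely irreducible, and $\delta(\Sigma)=\delta(\overline\Sigma)\ge d+1$.

Inflate $\Sigma$ to $\mathrm{GL}_2(F)$. If $p>2$, Theorem S shows that $\Sigma^{\rm la}$ has no infinitesimal character. ∎

**Proof of Corollary C.** Take $\pi$ from Theorem A, over $\overline{\mathbb F}_p$, and distinct unramified characters $\chi_1,\dots,\chi_{n-2}$ of $F^\times$. Let $P$ be the parabolic subgroup of type $(2,1,\dots,1)$. The representation $\operatorname{Ind}_P^{\mathrm{GL}_n(F)}(\pi\otimes\chi_1\otimes\dots\otimes\chi_{n-2})$ is irreducible and admissible [He, Thm. 1.1].

Its invariants of level $p^m$ have dimension $|(\mathrm{GL}_n/P)(\mathcal O/p^m)|\cdot\dim\pi^{K_m}$. Its Gelfand–Kirillov dimension is therefore $d\big(\binom n2-1\big)+\delta(\pi)>d\binom n2$. ∎
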